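\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bS}{\mathbb S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\p}{\partial}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\trdeg}{trdeg}

\title[Isometric immersions of parallelizable manifolds]{Smooth isometric immersions of parallelizable manifolds in dimension $n(n+1)/2+1$}
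\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider smooth isometric immersions of a Riemannian $n$-manifold into $\R^q$. They are the solutions of $n(n+1)/2$ equations in $q$ unknowns.

We prove that every parallelizable Riemannian manifold, compact or not, has such an immersion with $q=n(n+1)/2+1$, the first dimension in which the system is underdetermined. If the manifold is compact and $n\ge3$, the immersion can be taken to be an embedding. In particular, every closed orientable Riemannian $3$-manifold embeds smoothly and isometrically in $\R^7$.

The proof follows a scheme used by Bochi and Gourmelon in control theory. We define an algebraic set of poor jets, outside of which the linearized equation has a differential right inverse, and we show that it has infinite codimension among the nondegenerate jets of flat immersions. A transversality argument then produces flat models without poor jets, which we transplant to the manifold at a small scale.
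\end{abstract}

\maketitle

\section{Introduction}

\subsection{Basic definitions and a question}

Let $(M,g)$ be a Riemannian manifold of dimension $n\ge2$, without boundary. Smooth means $C^\infty$. A smooth map $f\colon M\to\R^q$ is an \emph{isometric immersion} if
\begin{equation}\label{e.iso}
\cD(f):=(f_i\cdot f_j)_{i,j}=g ,
\end{equation}
where subscripts denote partial derivatives. The number of equations is
$$s:=n(n+1)/2 .$$

Janet \cite{Ja} and Cartan \cite{Ca} solved \eqref{e.iso} locally with $q=s$ for analytic $g$. For $q<s$, a generic metric has no smooth local solution \cite{GR}. Nash \cite{Na56} found global smooth solutions for large $q$. His bound was lowered to $s+2n+3$ by Gromov \cite{Gr86} and to $\max\{s+2n,\,s+n+5\}$ by G\"unther \cite{Gu}. These three theorems rest on \emph{free} maps, whose first and second derivatives are linearly independent. Such maps exist only for $q\ge s+n$.

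Gromov has conjectured that much of Nash's theory survives for all $q>s$; see \cite{Gr17}, and \cite{DL} for a perturbation theorem when $q\ge s+n-\sqrt{n/2}+1/2$. The basic existence question in this range, for manifolds with trivial tangent bundle, is the following:
\begin{quote}
Does every parallelizable Riemannian $n$-manifold have a smooth isometric immersion into $\R^{s+1}$?
\end{quote}

For $n=2$, Poznyak \cite{Po} immersed compact plane domains in $\R^4$, and a recent preprint \cite{O1} does so for all closed surfaces. Another one \cite{O2} gives a smooth metric on a square with no smooth local isometric immersion into $\R^3$. For $n\ge3$, the existence theorems near dimension $s$ that we know of are local. They include results for $n=3,4$ (see \cite{BGY,Lo}) and a preprint \cite{Wa} whose title announces the optimal local dimension. We have not seen that preprint, and we claim no priority for the local case of the theorem below.

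\subsection{The main result}

The answer is positive in every dimension.

\begin{thm}\label{t.main}
Every smooth parallelizable Riemannian manifold of dimension $n\ge2$ has a smooth isometric immersion into $\R^{n(n+1)/2+1}$.
\end{thm}

No compactness, completeness or curvature assumption is made. So the theorem covers every metric on $\R^n$, on a torus, or on any other Lie group.

\begin{thm}[Addendum to Theorem~\ref{t.main}]\label{t.add}
If the manifold is compact and $n\ge3$, the immersion can be chosen to be an embedding.
\end{thm}

Orientable $3$-manifolds are parallelizable. Hence \emph{every closed orientable Riemannian $3$-manifold embeds smoothly and isometrically in $\R^7$}; G\"unther's bound gives $\R^{14}$. By \cite{GR}, the dimension in Theorem~\ref{t.main} cannot be lowered by two. By \cite{O2}, for $n=2$ it cannot be lowered at all.

From now on $q=s+1$.

\subsection{Reduction to the study of the set of poor jets}

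Bochi and Gourmelon \cite{BG} studied inputs of a control system at which the linearized response is onto for all initial states. They observed that this is a property of a jet, which they call \emph{rich} or \emph{poor} accordingly. They showed that poor jets form a semialgebraic set, computed its codimension, and concluded by transversality. We apply the same scheme to \eqref{e.iso}, although their matrix estimates are not used.

In \S\ref{ss.poor} we define real polynomials $P_r\ge0$ on the space of $r$-jets of maps $\R^n\to\R^q$. Where $P_r(j^rf)>0$, the linearization of $\cD$ at $f$ has a right inverse which is a differential operator. We call an $r$-jet \emph{poor} if $P_r$ vanishes on it.

It is not enough to know that poor jets are rare among all jets, because prescribing the metric is itself a condition of infinite codimension. At small scales every metric is nearly Euclidean, so the case that matters is the flat one. Call an $r$-jet \emph{flat} if it extends to an $(r+1)$-jet that satisfies $\cD(f)=\Id$ and the derivatives of this equation up to order $r$. Call it \emph{admissible} if it is real and flat, and the $s$ vectors
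\begin{equation}\label{e.janet}
f_1,\dots,f_n,\qquad f_{ab}\quad(a\le b<n)
\end{equation}
are linearly independent. Admissible $r$-jets depend on $d_r+O(1)$ parameters, where
$$d_r:=\binom{n+r}{n}+n\binom{n+r}{n-1}.$$

\begin{thm}\label{t.codim}
Let $\cP_r$ be the semialgebraic set of poor admissible $r$-jets. Then $d_r-\dim\cP_r\to\infty$ as $r\to\infty$.
\end{thm}

\subsection{Overview of the proofs}

Solving an underdetermined linear system by a differential operator is an idea of Gromov \cite[2.3.8]{Gr86}, who also saw the role of characteristic submanifolds. We show that if too many flat jets were poor, then too many flat maps would carry either a solution of the adjoint equation or a coisotropic variety of characteristic covectors. The difficulty is that these objects are first found on other maps, and must be followed along a degeneration in a non-Noetherian ring. We do this with valuations. Both objects are then excluded by counting parameters. For the second one we iterate Poisson brackets, as is done for singular trajectories in \cite{BK}.

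Next we build a model. Using corrugations in the style of \cite{Na54,Gu}, we obtain a free flat map of $n-1$ variables into $\R^s$. The cylinder over it is flat in $\R^{s+1}$, but its linearized equation is not controllable. A small wave makes it controllable at all points at once. This wave is a universally regular input in the spirit of \cite{So,BG}, used as in Coron's return method \cite{Co}. It gives us enough deformations to move off $\cP_r$.

The models live on products of spheres with Hopf flows, rather than on tori. This lets us map $M$ into the model almost along the orbits, although its coframe is not closed. A Nash--Moser argument removes the remaining error.

\subsection{Directions for future research}

We do not treat manifolds that are not parallelizable. Our model has a preferred direction and keeps the vectors \eqref{e.janet} independent everywhere, and in general there are topological obstructions to this. Embeddings of noncompact manifolds and the real analytic case are also left open here.

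\subsection{Organization of the paper}

Section~\ref{s.prelim} defines poor jets and states the implicit function theorem. Section~\ref{s.origin} identifies the two causes of poorness, and Section~\ref{s.codim} proves Theorem~\ref{t.codim}. The models are built in Section~\ref{s.models} and used in Section~\ref{s.main}. The appendices prove a lemma on valuations and the implicit function theorem.

\section{Preliminary facts on the poor jets}\label{s.prelim}

\subsection{The ideal of poor jets}\label{ss.poor}

Repeated indices are summed. The linearization of $\cD$ at $f$ is $L_fv=(f_i\cdot v_j+f_j\cdot v_i)$. Its formal adjoint sends a symmetric tensor $T$ to $-2\p_i(T^{ij}f_j)$.

Let $R$ be the polynomial ring over $\C$ in the components of the derivatives $f_\alpha$, $|\alpha|\ge1$. Let $R_r$ be the subring where $|\alpha|\le r$. Unless we say otherwise, jets do not record the value of the map. The total derivatives $\p_1,\dots,\p_n$ act on $R$, and an ideal is \emph{differential} if they preserve it. The residue field of a prime $\fp$ is written $\kappa(\fp)$.

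Let $\cM$ be the left module over the ring $R\langle\p\rangle$ of differential operators with generators $T^{ij}=T^{ji}$, $b^j$ and relations
\begin{equation}\label{e.stress}
f_{ij}T^{ij}+f_jb^j=0,\qquad \p_iT^{ij}=b^j .
\end{equation}
Write $e=(T,b)$ for the list of generators, and put
$$I:=\{p\in R;\ pe=0\}.$$
This ideal is stable under complex conjugation. Let $P_r$ be the sum of the squares of a finite set of real generators of $I\cap R_r$.

\begin{prop}\label{p.inverse}
There is a matrix $N$ of real elements of $R\langle\p\rangle$ such that, for every smooth $f$, the operator $h\mapsto N_f\big(h/P_r(j^rf)\big)$ is a right inverse of $L_f$ on the set where $P_r(j^rf)>0$.
\end{prop}

\begin{proof}
Eliminate $b$ from \eqref{e.stress}. The relation $P_rT=0$ says that $N'L^*=P_r$ for some matrix $N'$ over $R\langle\p\rangle$. Take real parts, and then formal adjoints.
\end{proof}

\subsection{Characteristic covectors}

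The symbol of \eqref{e.stress} is the map
$$\sigma(\xi)\colon(A,b)\mapsto(A^{ij}f_{ij}+b^jf_j,\ A\xi),$$
where $A$ is a symmetric matrix. It has one more row than columns. The covector $\xi$ is \emph{characteristic} if $\sigma(\xi)$ is not injective. For example, $dx_n$ is noncharacteristic exactly when the vectors \eqref{e.janet} are independent.

A pair $(\nu,\eta)$ annihilates the image of $\sigma(\xi)$ if and only if
\begin{equation}\label{e.coker}
\nu\cdot f_j=0,\qquad 2\,\nu\cdot f_{ij}+\xi_i\eta_j+\xi_j\eta_i=0 .
\end{equation}
For $\xi\ne0$, such a pair is determined by $\nu$. The signed maximal minors of $\sigma(\xi)$ give a polynomial solution $(\nu(\xi),\eta(\xi))$. It spans the solutions when $\xi$ is noncharacteristic. When $\xi$ is characteristic there are at least two independent solutions.

\subsection{An implicit function theorem}

Consider two Fr\'echet spaces with increasing norms $\|\cdot\|_k$, $k\ge0$, that satisfy the usual interpolation inequalities. Assume that the first has smoothing operators $S_\tau$, $\tau\ge1$, with
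$$\|S_\tau v\|_{k+j}\le C\tau^j\|v\|_k,\qquad\|v-S_\tau v\|_k\le C\tau^{-j}\|v\|_{k+j}.$$

\begin{prop}\label{p.NM}
Given $d\ge1$, there are integers $k_0,b$ with the following property. Let $Q$ be a continuous polynomial map of degree two between the two spaces. Suppose that for $\|u\|_d\le1/K$ the derivative $Q'(u)$ has a right inverse $\Psi_u$, and that
\begin{gather*}
\|Q(u)\|_k+\|\Psi_uQ(u)\|_k\le K_k(1+\|u\|_{k+d})\quad\text{for all }k,\\
\|\Psi_uh\|_1\le K\|h\|_d,\qquad\|Q'(u)v\|_0\le K\|v\|_1,\qquad\|Q''(v,v)\|_0\le K\|v\|_1^2 .
\end{gather*}
Suppose that $K\ge K_{k_0}$, and that $K$ is large in terms of $d$ and of the smoothing and interpolation constants of order at most $k_0+d$. If $\|Q(0)\|_0\le K^{-4b}$, then $Q(u)=0$ for some $u$ with $\|u\|_d\le1/K$.
\end{prop}

What matters is that the threshold is a fixed power of $K$. The proof is in Appendix~\ref{a.NM}. In our applications $Q(u)=\cD(f+u)-g$, and $\Psi_u$ is locally a differential operator whose coefficients are rational functions of a jet of $f+u$. The hypotheses then follow, for a suitable $d$, from the chain rule and interpolation. One can take for $K$ a fixed power of any large number that bounds finitely many derivatives of the data and the reciprocals of the denominators.

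\section{The two causes of poorness}\label{s.origin}

\subsection{Statement}

On $R[\xi]=R[\xi_1,\dots,\xi_n]$ we use the Poisson bracket
$$\{a,a'\}=\p_{\xi_i}a\;\p_ia'-\p_ia\;\p_{\xi_i}a' .$$
A prime $\fP\subset R[\xi]$ is \emph{characteristic} if it is closed under the bracket, contains the maximal minors of $\sigma$, and does not contain all the $\xi_i$. A differential prime $\fp\subset R$ is \emph{stressed} if $\kappa(\fp)\otimes_R\cM\ne0$.

\begin{prop}\label{p.causes}
Let $\fa\subset R$ be a differential ideal, and let $\fz$ be a prime containing $\fa+I$. Then there is a stressed prime $\fp$ with $\fa\subset\fp\subset\fz$, or a characteristic prime $\fP$ with $\fa\subset\fP\cap R\subset\fz$.
\end{prop}

The main tool is the following lemma, proved in Appendix~\ref{a.val}.

\begin{lemma}\label{l.val}
Let $A$ be a local $\C$-algebra with maximal ideal $\fQ$ and commuting derivations $\nabla=(\delta_1,\dots,\delta_m)$. Let $\fP$ be a prime. Choose $p_1,\dots,p_k\in\fP$ whose gradients form a basis of the span of $\nabla\fP$ in $\kappa(\fP)^m$. Let $\Delta\notin\fP$ be a $k\times k$ minor of these gradients, with $\Delta=1$ if $k=0$. Suppose that $\psi\in\Delta A\smallsetminus\fP$ and that $\psi$ and all its derivatives lie in $\fQ$.

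Then there are a valuation ring $(O,\fm)$ and a homomorphism $\phi\colon A\to O$ such that $\phi(\fP)=0$, $0\ne\phi(\psi)\in\fm$, and
\begin{equation}\label{e.mono}
v\cdot\phi(\nabla a)\in\phi(a)\,O
\end{equation}
for all $a\in A$ and all $v\in O^m$ that annihilate $\phi(\nabla p_1),\dots,\phi(\nabla p_k)$.
\end{lemma}

\subsection{Degeneration of characteristic primes}

\begin{lemma}\label{l.char}
If there is a characteristic prime $\fP_0$, homogeneous in $\xi$, with $\fP_0\cap R\subset\fz$, then the conclusion of Proposition~\ref{p.causes} holds.
\end{lemma}

\begin{proof}
Projective space is proper, so there is a prime $\fQ\supset\fP_0$ with $\fQ\cap R=\fz$ that does not contain all the $\xi_i$. By Zorn's lemma, take $\fP$ maximal among the primes between $\fP_0$ and $\fQ$ that are closed under the bracket. It is characteristic, and we claim that it contains $\fa$.

Otherwise take $\epsilon\in\fa\smallsetminus\fP$. Apply Lemma~\ref{l.val} to $A=R[\xi]_\fQ$, with its $2n$ derivations, and to $\psi=\epsilon\Delta$. The prime $\fP'=R[\xi]\cap\phi^{-1}(\fm)$ lies in $\fQ$ and strictly contains $\fP$.

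Let $E$ be the span of the $\phi(\nabla p_i)$ over the fraction field of $O$. It is isotropic, because $\{p_i,p_j\}\in\fP$. The modules $E\cap O^{2n}$ and its annihilator in $O^{2n}$ are direct summands, so their reductions modulo $\fm$ are the annihilators of each other. By \eqref{e.mono}, the reduced gradient of any element of $\fP'$ therefore lies in the reduction of $E\cap O^{2n}$, which is isotropic. So $\fP'$ is closed under the bracket, contradicting maximality.
\end{proof}

\subsection{Minimal primes}

\begin{lemma}\label{l.min}
Let $\fp$ be a minimal prime over $I$. Then $\fp$ is stressed, or $\fp=\fP_0\cap R$ for a homogeneous characteristic prime $\fP_0$.
\end{lemma}

\begin{proof}
Localize at $\fp$. Then $e\ne0$, and each element of $\fp$ has a power that kills $e$.

Suppose that $\fp$ is not differential. The covectors $\p p=(\p_ip)_i$, $p\in\fp$, form a nonzero subspace $E\subset\kappa(\fp)^n$. Given $p\in\fp$, take $k$ with $p^ke\ne0=p^{k+1}e$. Then
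$$0=\p_i(p^{k+1}T^{ij})=(k+1)\,p^k(\p_ip)\,T^{ij},$$
so $\sigma(\p p)\,p^ke=0$. Hence no maximal minor of $\sigma(\p p)$ is a unit, and every element of $E$ is characteristic.

Let $\fP_0$ be the ideal of polynomials that vanish on $E$. After localization it is generated by $\fp$ and by the forms $v^i\xi_i$ such that $v^i\p_i$ preserves $\fp$. This set of generators is closed under the bracket, so $\fP_0$ is characteristic.

Now suppose that $\fp$ is differential but not stressed. Then $e=Qe$ for a matrix $Q$ of operators, of order at most $l$ say, with coefficients in $\fp$. We count as in Levi's lemma \cite{Le}. Write $Q^k$ with its coefficients on the right. Each term contains a product of $k$ derivatives of coefficients of $Q$, of total order at most $kl$. At least $k/2$ of the factors have order at most $2l$, and so belong to a fixed finite subset of $\fp$. For large $k$ every such product kills $e$. Thus $e=Q^ke=0$, a contradiction.
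\end{proof}

\subsection{Proof of Proposition~\ref{p.causes}}

Apply Lemma~\ref{l.min} to a minimal prime over $I$ contained in $\fz$. By Lemma~\ref{l.char}, we may assume that it is stressed. A differential prime $\fp$ fails to be stressed exactly when $ae\in\fp\cM$ for some $a\notin\fp$. So a union of a chain of stressed primes is stressed. Let $\fp$ be maximal among stressed primes in $\fz$. We may assume that there is $\epsilon\in\fa\smallsetminus\fp$, and it suffices to produce a prime $\fP_0$ as in Lemma~\ref{l.char}. Put $E=\kappa(\fp)\otimes\cM$.

\medskip\noindent\emph{The case $\dim E=\infty$.}
We use Gabber's theorem \cite{Ga}: over a filtered ring whose graded ring is a commutative Noetherian $\mathbb Q$-algebra, the minimal primes of the graded module of a finitely generated module are closed under the Poisson bracket. Filter $E$ by order, with $e$ in degree $0$. The graded $\kappa(\fp)[\xi]$-module is killed by the maximal minors of $\sigma$. It has infinite dimension, so one of its minimal primes does not contain all the $\xi_i$. Its preimage in $R[\xi]$ is the required $\fP_0$.

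\medskip\noindent\emph{The case $\dim E<\infty$: a lattice.}
Choose a basis of $E$. Let $\psi\notin\fp$ be a common multiple of $\epsilon$, of the denominators of the connection matrices and of the coordinates of $e$, and of the numerator of one nonzero coordinate of $e$. Apply Lemma~\ref{l.val} to $A=R_\fz$ and the prime $\fp$; here $k=0$.

By \eqref{e.mono}, the $\p_i$ descend to the fraction field $F$ of $\phi(A)$. They satisfy $|\p_ix|\le|x|$, where the valuation is written multiplicatively. The prime $\fp'=R\cap\phi^{-1}(\fm)$ is differential, and $\fp\subsetneq\fp'\subset\fz$. Applying $\phi$ to coordinates, we get a finite-dimensional $F$-vector space with commuting connections $\nabla_i$, and a nonzero solution $e=(e_l)$ of \eqref{e.stress} in it.

For each $i,l$, let $\nabla_i^\mu+a_1\nabla_i^{\mu-1}+\dots+a_\mu$ be the monic operator of least order that kills $e_l$. Let $\gamma$ be the maximum of $1$ and of all the $|a_j|^{1/j}$. If $\gamma=1$ put $h=1$. Otherwise adjoin a transcendental constant $h$ to $F$, with $|\sum x_jh^j|=\max|x_j|\gamma^{-j}$. The inequality $|\p_ix|\le|x|$ persists. From now on $O,\fm$ refer to this field, and $\Bbbk=O/\fm$ is a differential field.

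Let $\Gamma$ be the $O$-span of all $(h\nabla)^\alpha e_l$. The monic equations lower the total order of any such vector with a large $\alpha_i$. So $\Gamma$ is finitely generated, hence free. In a basis of $\Gamma$ write $h\nabla_i=h\p_i+B_i$. Bars denote reduction modulo $\fm$. The space $\bar\Gamma\ne0$ is generated by $\bar e$ under the reduced operators.

If $\gamma=1$, then $\bar\Gamma$ is a quotient of $\Bbbk\otimes\cM$. So $\fp'$ is stressed, contradicting maximality. Hence $h\in\fm$, and the reduced operators are commuting linear maps $\bar B_i$.

\medskip\noindent\emph{A characteristic covector.}
Take $i,l$ where $\gamma$ is attained. The span of the vectors $(h\nabla_i)^je_l$ has two lattices stable under $h\nabla_i$: the one they generate, and the trace of $\Gamma$. On the first, the reduced operator is not nilpotent. Two lattices have bases that differ by a diagonal matrix $G$, and $hG^{-1}\p_iG$ vanishes modulo $\fm$. So the two reduced operators have the same characteristic polynomial, and $\bar B_i$ is not nilpotent.

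Thus the $\bar B_j$ have a joint eigenvalue $\bar\xi\ne0$ over an algebraic closure of $\Bbbk$. A common left eigenvector takes $\bar e$ to a nonzero element of $\ker\sigma(\bar\xi)$.

We claim that $\p_i\bar\xi_j=\p_j\bar\xi_i$. For $w\in\C^n$ put $B_w=w^iB_i$ and $\p_w=w^i\p_i$. Commutation of the $\nabla_i$ gives $h(\p_wB_j-\p_jB_w)+[B_w,B_j]=0$, and therefore
$$\tr\big(B_w^k\,(\p_wB_j-\p_jB_w)\big)=0\qquad(k\ge0).$$
For generic $w$, the spectral projector $\Pi$ of $\bar\xi$ is a polynomial in $\bar B_w$. So we may reduce this identity and replace $\bar B_w^k$ by $\Pi$. A derivative of $\Pi$ exchanges the image and the kernel of $\Pi$, so
$$\tr(\Pi\,\p_i\bar B_j)=\p_i\tr(\Pi\bar B_j)=(\operatorname{rank}\Pi)\,\p_i\bar\xi_j .$$
The claim follows.

Let $\fP_0\subset R[\xi]$ be the ideal of the line spanned by $\bar\xi$, so $\fP_0\cap R=\fp'$. For homogeneous $a\in\fP_0$, differentiating $a(\bar\xi)=0$ gives $\p_ia=-\p_{\xi_j}a\;\p_i\bar\xi_j$ at $\bar\xi$. By the claim, $\fP_0$ is closed under the bracket. \qed

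\section{Proof of the codimension theorem}\label{s.codim}

In this section $\fa$ is the differential ideal generated by the $f_i\cdot f_j-\delta_{ij}$, and $c=q-n$.

\subsection{Counting flat jets}\label{ss.count}

Consider a flat jet, over a field of characteristic zero, that has a noncharacteristic covector. Its second derivatives lie in the orthogonal complement $\mathcal N$ of $f_1,\dots,f_n$. So its Taylor expansion is $(x_j+X_j)f_j+u$, where $X=O(x^3)$, and $u=O(x^2)$ takes values in $\mathcal N$. A superscript $(r)$ denotes the homogeneous part of degree $r$.

Let $r\ge3$. Differentiating $f_{ij}\cdot f_k=0$ shows that $X^{(r)}$ is a polynomial in the $(r-1)$-jet. Put $Y_j=X_j^{(r+1)}+\p_ju^{(2)}\cdot u^{(r)}$. The part of degree $r$ of the flatness equation is
\begin{equation}\label{e.tower}
\p_iY_j+\p_jY_i-2f_{ij}\cdot u^{(r)}=\text{a function of the $(r-1)$-jet}.
\end{equation}
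The left side is an operator with constant coefficients. Its transposed symbol is injective at a noncharacteristic covector, hence injective on polynomials. By duality the operator is onto in each degree. In its kernel, $Y$ is determined by $u^{(r)}$.

Hence $u^{(r)}$ lies in an affine space, determined by the $(r-1)$-jet, whose direction $H_r$ has dimension
$$n\binom{n+r}{n-1}+(c-s)\binom{n+r-1}{n-1}=d_r-d_{r-1}.$$
By \eqref{e.coker}, $H_r$ contains the plane waves $\nu(\zeta)(\zeta\cdot x)^r$.

For a prime $\fp\supset\fa$, let $\kappa_r\subset\kappa(\fp)$ be the field generated by $R_r$. Call $\fp$ \emph{thick} if $\trdeg_\C\kappa_r\ge d_r-O(1)$ and the zero set of $\fp\cap R_2$ contains an admissible $2$-jet. A prime between $\fa$ and a thick prime is thick. Below, $\zeta$ is a covector of indeterminates. Over a thick prime it is noncharacteristic and $\nu(\zeta)\cdot\nu(\zeta)\ne0$, because both properties hold for $dx_n$ at an admissible jet.

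\subsection{Stressed primes}

\begin{lemma}\label{l.nostress}
No thick prime is stressed.
\end{lemma}

\begin{proof}
Otherwise take a linear form $\lambda$ on $\kappa(\fp)\otimes\cM$ with $T_0:=\lambda(T)\ne0$. The series $\sum\lambda(\p^\alpha e)x^\alpha/\alpha!$, again written $(T,b)$, solves \eqref{e.stress} along the Taylor series of $f$. Let $K_r$ be generated over $\kappa_r$ by the coefficients of $T$ of degree at most $r-2$.

The tangential part of the first equation in \eqref{e.stress} is $b^k+b^j\p_jX_k+T^{ij}\p_i\p_jX_k=0$. Take its part of degree $r-3$, and then the normal part in degree $r-2$. With $S=T^{(r-2)}$, we find that
$$\p_iS^{ij}\qquad\text{and}\qquad S^{ij}f_{ij}+T_0^{ij}\p_i\p_ju^{(r)}$$
have coefficients in $K_{r-1}$. Together with \eqref{e.tower}, this is a linear system with constant coefficients for $(Y,u^{(r)},S)$.

Its symbol is injective at $\zeta$. Indeed, let $(y,w,S)$ be in the kernel. Then $(w,-y)$ is a multiple of $(\nu(\zeta),\eta(\zeta))$, and
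$$S\zeta=0,\qquad S^{ij}f_{ij}+T_0(\zeta,\zeta)\,w=0 .$$
Multiplying the last equation by $w$ gives $T_0(\zeta,\zeta)\,w\cdot w=0$. So $w=0$ and $y=0$. Then $S=0$, since $\zeta$ is noncharacteristic.

Thus a fixed nonzero homogeneous operator, a maximal minor of the symbol, kills every component of a solution of the homogeneous system. These solutions therefore form a space of dimension $O(r^{n-2})$. Summing over $r$ gives $\trdeg K_r=O(r^{n-1})$, which contradicts thickness.
\end{proof}

\subsection{Spaces of symmetric matrices}

For a flat $2$-jet put $\Lambda=\{A;\ A^{ij}f_{ij}=0\}$. Then $\xi$ is characteristic if and only if $A\xi=0$ for some nonzero $A\in\Lambda$.

Call a space $\Lambda$ of symmetric matrices \emph{general} if it has dimension $n-1$ and, over the algebraic closure, there are no nonzero $A\in\Lambda$, $\xi$, $\eta$ such that
\begin{equation}\label{e.general}
A\xi=A\eta=0,\qquad A'(\xi,\eta)=0\ \text{ for all }A'\in\Lambda .
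\end{equation}
This is a Zariski open condition.

\begin{lemma}\label{l.general}
\textup{(a)} For generic real $\zeta_1,\dots,\zeta_c$, the space $\{A;\ A(\zeta_j,\zeta_j)=0\text{ for all }j\}$ is general.

\textup{(b)} If $A_1,\dots,A_{n-1}$ is a basis of a general space, then the maximal minors of $(A_1\zeta,\dots,A_{n-1}\zeta)$ have no common factor.
\end{lemma}

\begin{proof}
Regard \eqref{e.general}, with $A=\sum t_aA_a$, as linear conditions on the tuple $(A_a)$. For independent $\xi,\eta$ there are $(2n-1)+(n-2)=3n-3$ conditions, while $([t],[\xi],[\eta])$ has $3n-4$ parameters. For proportional $\xi,\eta$ the numbers are $2n-2$ and $2n-3$. So general spaces are dense.

The traceless diagonal quadrics meet transversally at the points $[1:\pm1:\dots:\pm1]$, and no other quadric contains all these points. Hence a nearby real general space is also the space of all quadrics through some $c$ real points. This proves (a).

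The absence of solutions to \eqref{e.general} says that the $n$ equations $A\xi=0$ have independent differentials at their zeros with $A,\xi\ne0$. So these zeros form a set of dimension at most $n-3$ in $\mathbb P(\Lambda)\times\mathbb P^{n-1}$. Its projection to $\mathbb P^{n-1}$ contains no hypersurface, which is (b).
\end{proof}

\subsection{Characteristic primes}

\begin{lemma}\label{l.nochar}
If $\fP$ is a characteristic prime, then $\fp=\fP\cap R$ is not thick.
\end{lemma}

\begin{proof}
Suppose that it is. For $p\in R_r[\xi]$ define elements of $\kappa(\fP)[\zeta]$ by
$$s_r(p)=\sum_{|\alpha|=r}\zeta^\alpha\,\nu(\zeta)\cdot\frac{\p p}{\p f_\alpha},\qquad\ell_p=\zeta_i\,\p_{\xi_i}p .$$

\noindent\emph{Step 1.} We claim that for all $m,m'\in\fP\cap R_2[\xi]$,
\begin{equation}\label{e.symbols}
\ell_m\,s_2(m')=\ell_{m'}\,s_2(m).
\end{equation}
We may assume that $\ell_m\ne0$. Put $p_3=\{m,m'\}$ and $p_{r+1}=\{m,p_r\}$. Each $p_r$ lies in $\fP\cap R_r[\xi]$ and is affine in the derivatives of order $r$. Moreover
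$$s_r(p_r)=\ell_m^{r-3}\big(\ell_m\,s_2(m')-\ell_{m'}\,s_2(m)\big).$$
The transcendence degree of $\kappa_r(\xi)$ over $\kappa_{r-1}(\xi)$ is at most $\dim H_r$. By thickness, equality holds for large $r$. Then $u^{(r)}$ is a generic point of its affine space, so the linear part of $p_r$ vanishes on $H_r$. Evaluating on a plane wave gives $s_r(p_r)=0$, as claimed.

\medskip\noindent\emph{Step 2.} We show that $\Lambda$ is general over $\kappa_2$. Let $V$ be the zero set of $\fp\cap R_2$.

The covector $\xi$ satisfies a nonzero polynomial equation over $\kappa_2$, namely a minor of $\sigma$. An equation of least degree gives $m$ with $\ell_m\ne0$. By \eqref{e.symbols}, $s_2$ vanishes on $\fp\cap R_2$. So for each numerical $\zeta$, the vector field $\dot f_{ij}=\nu(\zeta)\zeta_i\zeta_j$ preserves $V$. If $\zeta$ is noncharacteristic, then moving in this direction changes neither that property nor the line spanned by $\nu(\zeta)$. Hence $V$ contains the whole straight line in this direction.

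Start from an admissible jet in $V$. Take generic real $\zeta_1,\dots,\zeta_c$ and a large number $t$. For $k=1,\dots,c$ in turn, add $t\,\nu_k\,\zeta_k\otimes\zeta_k$ to the second derivatives. Here $\nu_k$ is a unit vector along $\nu(\zeta_k)$ at the current jet; if necessary we first move $\zeta_k$ by less than $1/t$ to make it noncharacteristic. We stay in $V$.

The space $\{A;\ A\zeta_k=0\}$ has dimension $c-1$, and the forms $A\mapsto A(\zeta_j,\zeta_j)$, $j<k$, are independent on it. By \eqref{e.coker}, $\nu_k\cdot A^{ij}f_{ij}=0$ on this space. Therefore $\nu_k\cdot\nu_j=O(1/t)$ for $j<k$. As $t\to\infty$, the space $\Lambda$ of the final jet thus tends to the space in Lemma~\ref{l.general}(a). By openness, $\Lambda$ is general at the generic point of $V$.

\medskip\noindent\emph{Step 3.} Over $\kappa_2(\xi)$ take a nonzero $A\in\Lambda$ with $A\xi=0$, and independent solutions $(\nu_0,\eta_0)$, $(\nu_1,\eta_1)$ of \eqref{e.coker}. Clear denominators, lift them to $R_2[\xi]$, and put
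$$m_k=\nu_k\cdot A^{ij}f_{ij}+A(\xi,\eta_k)\in\fP\qquad(k=0,1).$$
When we differentiate $m_k$, the terms with a derivative of $A$ or of $(\nu_k,\eta_k)$ add up to an element of $\fP$. Hence
$$\ell_k:=\ell_{m_k}=A(\zeta,\eta_k),\qquad s_2(m_k)=A(\zeta,\zeta)\;\nu_k\cdot\nu(\zeta).$$

Since $\dim\Lambda=n-1$, the $f_{ij}$ span $\mathcal N$. So $\eta_0\ne0$, and then $\ell_0\ne0$ because $\Lambda$ is general. We can also write $\nu_k=B_k^{ij}f_{ij}$. The symmetric matrices $B_0,B_1$ and a basis $A_1,\dots,A_{n-1}$ of $\Lambda$ are linearly independent.

By \eqref{e.symbols} and \eqref{e.coker}, the covector $\eta(\zeta)\ne0$ annihilates $(\ell_0B_1-\ell_1B_0)\zeta$. It also annihilates the $n-1$ independent vectors $A_a\zeta$. Therefore
$$\ell_0B_1\zeta-\ell_1B_0\zeta=\sum l_a\,A_a\zeta$$
for rational functions $l_a$, homogeneous of degree one. By Cramer's rule and Lemma~\ref{l.general}(b), they are linear forms.

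We have found a relation $\sum l_j\,C_j\zeta=0$, with independent symmetric matrices $C_j$ and linear forms $l_j$ that are not all zero. It implies $\sum l_j\,C_j(\zeta,\zeta)=0$. Taking the gradient and using the relation again gives $\sum C_j(\zeta,\zeta)\,\nabla l_j=0$. So all the $l_j$ vanish, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{t.codim}}

By \S\ref{ss.count}, $\cP_r$ projects into $\cP_{r-1}$ with fibers of dimension at most $d_r-d_{r-1}$. So $d_r-\dim\cP_r$ is nondecreasing. Suppose that it is eventually constant.

For large $r$, each top-dimensional component of the Zariski closure of $\cP_r$ then dominates a top-dimensional component of the closure of $\cP_{r-1}$. By K\"onig's lemma there is a compatible sequence of such components. The union of their ideals is a thick prime containing $\fa+I$. Proposition~\ref{p.causes} now contradicts Lemma~\ref{l.nostress} or Lemma~\ref{l.nochar}. \qed

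\section{Construction of the models}\label{s.models}

Fix $N=10^n$, and let $\bS$ be the unit sphere of $\C^N$. A \emph{Hopf space} is a finite product of copies of $\bS$ with an action of $\R^m$, where $y$ acts on each factor as $e^{i\lambda(y)}$ for some linear form $\lambda$. Derivatives and jets are taken along the orbits. So it makes sense to call a map $G$ on a Hopf space \emph{free}, or \emph{flat} if $\cD(G)=\Id$.

On a product $\cY\times\bS$, we write $\p_\theta$ for the generator of the rotation of the last factor, and $\av{\cdot}$ for the mean over its circles. The primitive $\p_\theta^{-1}$ is taken with mean zero.

\subsection{Choice of velocities}

\begin{lemma}\label{l.velocity}
Let $\p_1,\dots,\p_k$ be pointwise independent vector fields on a closed manifold $\cY$. Let $E\subset\cY\times\R^l$ be a trivial subbundle of rank $k+3$, with orthogonal projection $\pi$. Let $p,\beta_1,\dots,\beta_k$ be sections of $E$, and let $\rho>|p|$ be a smooth function. Then there is a section $v$ of $E$ over $\cY\times\bS$ with $|v|=\rho$ and $\av v=p$, such that
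\begin{equation}\label{e.velocity}
v,\qquad\p_\theta v,\qquad\pi\p_av+\beta_a\quad(a\le k)
\end{equation}
are everywhere linearly independent.
\end{lemma}

\begin{proof}
Trivialize $E$ orthogonally, so that $v/\rho$ becomes a map to $S^{k+2}$. A large multiple $\chi$ of $\operatorname{Re}\sum_jz_j^j$ takes all values in $[-1,1]$ on each circle of $\bS$. Choose a curve $\gamma\colon\R\to S^{k+2}$ such that all values of $p/\rho$ are interior to the convex hull of $\gamma([-1,1])$. Put $v_0=\rho\,\gamma\circ\chi$.

Independence of \eqref{e.velocity} is an open first order relation. It asks for $k+1$ independent vectors in the $(k+2)$-dimensional space $E/\R v$. On a principal subspace it holds everywhere, nowhere, or off an affine subspace of codimension two. So it is ample. It has a formal solution over $v_0$, because $\gamma\circ\chi$ is null-homotopic. Open ample relations satisfy the $C^0$-dense $h$-principle \cite[\S18.4]{EM}, so there is a solution $v$ arbitrarily $C^0$-close to $v_0$.

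On each circle, $p$ is still interior to the convex hull of the values of $v$. Thus $w\mapsto\log\av{e^{w\cdot(v-p)}}$ is proper and has positive definite Hessian. Its minimum depends smoothly on the circle, and gives a density $\mu>0$ with $\av\mu=1$ and $\av{\mu v}=p$. Let $\Theta$ rotate each point by the angle $\p_\theta^{-1}(\mu-1)$. This is a diffeomorphism, and $v\circ\Theta^{-1}$ has mean $p$. It rescales $\p_\theta$ and adds multiples of $\p_\theta$ to the $\p_a$, so independence is preserved.
\end{proof}

\subsection{Free flat maps}

\begin{prop}\label{p.free}
For each $m\ge1$, some Hopf space for $\R^m$ has a free flat map into $\R^{m(m+3)/2+1}$.
\end{prop}

\begin{proof}
\emph{A free map.} We use induction, starting from a point in $\R$. Let $G\colon\cY\to\R^{k(k+3)/2+1}$ be free for an action of $\R^k$. Add $k+2$ coordinates to the target. The orthogonal complement $E$ of the $G_a,G_{ab}$ is then trivial of rank $k+3$. Apply Lemma~\ref{l.velocity} with $p=\beta_a=0$ and $\rho=1$. For small $\epsilon>0$, the map $G+\epsilon\,\p_\theta^{-1}v$ is free on $\cY\times\bS$, with $\p_{k+1}=\p_\theta$.

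Now let $G$ be free for $\R^m$. Choose constant covectors $\xi_j$ whose squares form a basis of the quadratic forms and add up to $\Id$. After scaling $G$ down, $\Id-\cD(G)=\sum a_j^2\xi_j^2$ with smooth $a_j>0$. So it suffices to add one term $a^2\xi^2$ to the metric while keeping freeness, at the cost of one more factor $\bS$.

\medskip\noindent\emph{Adding a square.} Take a basis $\p_t,\p_a$ of $\R^m$ with $\xi(\p_t)=1$ and $\xi(\p_a)=0$. Let $E$ be the orthogonal complement of the $G_a,G_{ab}$. It has rank $m+2$. It is trivial, since it is orientable and the projections of $G_t,G_{ta},G_{tt}$ are independent. Apply Lemma~\ref{l.velocity} with
$$p=\pi G_t,\qquad\rho^2=|p|^2+a^2,\qquad\beta_a=\pi\p_a(G_t-p),$$
and put $V=G_t-p+v$.

On $\cY\times\bS$, let the $t$-direction act by $D_t=\p_t+\epsilon^{-1}\p_\theta$. We seek a formal solution $G+\sum_{j\ge1}\epsilon^jU_j$. Write $\tilde U=U-\av U$, and take $\tilde U_1=\p_\theta^{-1}(v-p)$. Then the equation holds at order zero. At order $j\ge1$ it reads
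\begin{align}
G_a\cdot\p_bU_j+G_b\cdot\p_aU_j&=*,\tag{$ab$}\\
G_a\cdot(\p_\theta U_{j+1}+\p_tU_j)+V\cdot\p_aU_j&=*,\tag{$at$}\\
V\cdot\p_\theta U_{j+1}&=*.\tag{$tt$}
\end{align}
The first right side depends on $U_1,\dots,U_{j-1}$, the second on these and $\tilde U_j$, and the third on $U_1,\dots,U_j$.

Suppose that $U_1,\dots,U_{j-1},\tilde U_j$ are known and that the part of mean zero of $(ab)_j$ holds. For $j=1$ this is so, because $\tilde U_1$ takes values in $E$. As $\av V=G_t$, the means of $(ab)_j$ and $(at)_j$ prescribe components of $L_G\av{U_j}$. They can be solved by Nash's formula: $L_Gw=h$ follows from $w\cdot G_i=0$ and $2w\cdot G_{il}=-h_{il}$.

The rest of $(at)_j$ determines $G_a\cdot\tilde U_{j+1}$. The part of mean zero of $(ab)_{j+1}$ then determines $G_{ab}\cdot\tilde U_{j+1}$. Finally, $(tt)_j$ becomes $v\cdot\p_\theta\pi\tilde U_{j+1}=\varphi$ with $\varphi$ known. Let $\Pi_v$ be the projection of $E$ onto $v^\perp$. Its mean is positive definite, since the direction of $v$ varies on each circle. So for a suitable section $w$, constant on circles, $\varphi v/\rho^2+\Pi_vw$ has mean zero. We take its primitive as $\pi\tilde U_{j+1}$. This completes the induction.

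Let $G_\epsilon$ be a truncation with error $O(\epsilon^J)$. Then $D_tG_\epsilon$, $\epsilon D_t^2G_\epsilon$, $\p_aD_tG_\epsilon$ converge to vectors whose projections to $E$ are \eqref{e.velocity}. So $G_\epsilon$ is free, and Nash's formula satisfies Proposition~\ref{p.NM} with $K=\epsilon^{-C}$, where $C$ is independent of $J$. For $J$ large and $\epsilon$ small we obtain an exact free solution.
\end{proof}

\subsection{A controllable wave on the cylinder}

Take $m=n-1$ in Proposition~\ref{p.free}. We get a free flat map $G\colon\cY\to\R^s$. Let $\nu$ be a unit normal to the $G_a,G_{ab}$ in $\R^s$. Put $\cX=\cY\times\bS$, with $\p_n=\p_t=\p_\theta$, and write $\R^q=\R^s\oplus\R e_0$.

The cylinder $F_0=te_0+G$ has a differential that is well defined on $\cX$, and its jets are admissible. We deform it as
\begin{equation}\label{e.ansatz}
F=(1-\delta^2/2)\,te_0+Z,\qquad Z=G+\delta\psi\nu+\delta^2W,
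\end{equation}
where $\psi\colon\cX\to\R$ and $W\colon\cX\to\R^q$, with $W\perp\nu$. Since $L_{F_0}(\psi\nu)=0$, the quotient
\begin{equation}\label{e.scaled}
\delta^{-2}(\cD(F)-\Id)=L_{F_0}W+\cD(\psi\nu)-dt^2+O(\delta)
\end{equation}
is a polynomial in $\delta$.

We first solve it at $\delta=0$. Let $(\rho_k)_{k\ge1}$ be the components of an embedding of $\cY$ into a unit sphere. Let $\chi_k$ be the function $\operatorname{Re}\sum_jz_j^{kN+j}$ on $\bS$, rescaled on each circle so that $\av{(\p_t\chi_k)^2}=1$. Put
$$\psi^0=\sum\rho_k\chi_k .$$
Distinct $\chi_k$ have disjoint frequencies. Hence $\av{(\psi^0_t)^2}=1$ and $\av{\psi^0_t\psi^0_a}=0$. So the $tt$ and $ta$ components of \eqref{e.scaled} can be integrated for $W\cdot e_0$ (with mean zero) and $W\cdot G_a$. The $ab$ components then give $W\cdot G_{ab}$. Call the solution $W^0$.

The functions $\p_t\chi_k$, $\p_t^2\chi_k$ are mutually orthogonal on each circle, and the vectors $\p_a\rho$ are independent. Therefore:
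\begin{equation}\label{e.regular}
\psi^0_{tt},\ \psi^0_{t1},\dots,\psi^0_{t,n-1}\text{ are linearly independent on every circle.}
\end{equation}
Let $\cL$ be the linearization of \eqref{e.scaled} at $\delta=0$ and $(\psi^0,W^0)$.

\begin{lemma}\label{l.control}
The operator $\cL$ is onto on smooth functions on $\cX$. For $r\ge1$ and $x\in\cX$, the $r$-jets at $x$ of elements of $\ker\cL$, values included, form a space of dimension at least $d_r$.
\end{lemma}

\begin{proof}
For a variation $(\psi,W)$ put $Y_i=W\cdot\p_iF_0+\psi\,\psi^0_i$. The equation $\cL(\psi,W)=h$ is
\begin{align*}
2\p_tY_t-2\psi^0_{tt}\psi&=h_{tt},\\
\p_tY_a+\p_aY_t-2\psi^0_{ta}\psi&=h_{ta},\\
\p_aY_b+\p_bY_a-2W\cdot G_{ab}-2(\psi^0_{ab}-\psi^0\nu_a\cdot\nu_b)\psi&=h_{ab}.
\end{align*}
The last line just defines $W\cdot G_{ab}$. The first two form a control system with state $Y$ and input $\psi$.

Let $h$ have compact support in a box $\Omega\times I_0$, where $I_0$ is a $t$-interval. We claim that there is a solution with compact support in the same box. The functions in \eqref{e.regular} are trigonometric polynomials in $t$. So, together with $t\psi^0_{tt}$, they are independent on every interval. Inverting their Gram matrix with respect to a bump function, we find a smooth $\psi$ supported in the box with
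$$\int(h_{tt}+2\psi^0_{tt}\psi)\,dt=\int t\,(h_{tt}+2\psi^0_{tt}\psi)\,dt=\int(h_{ta}+2\psi^0_{ta}\psi)\,dt=0 .$$
Integration gives a compactly supported $Y_t$ with $\int Y_t\,dt=0$, and then compactly supported $Y_a$. This proves the claim. Surjectivity follows by a partition of unity.

Near $x$ we can solve the homogeneous system with any $\psi$ and any initial value of $Y$ at $t=t(x)$. Take these data compactly supported in $\Omega$, and cut off the solution in $t$. By the claim, the error can be corrected away from $x$. So all such germs occur in $\ker\cL$.

The $r$-jet of a solution determines the $r$-jets of $Y$ and of $\p_iY_j+\p_jY_i$, hence the $(r+1)$-jet of $Y$. So it determines the $r$-jet of $\psi$ and the $(r+1)$-jet of the initial value. These are $d_r$ free parameters.
\end{proof}

\subsection{Avoiding the poor jets}

\begin{prop}\label{p.model}
There are $r$ and $a$ with the following property. For all $J,k$ and all sufficiently small $\delta>0$, there is a smooth $Z\colon\cX\to\R^q$ such that $F=(1-\delta^2/2)\,te_0+Z$ satisfies
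$$\|Z\|_{C^k}\le\delta^{-1},\qquad|\cD(F)-\Id|\le\delta^J,\qquad P_r(j^rF)\ge\delta^a\quad\text{on }\cX .$$
\end{prop}

\begin{proof}
By Theorem~\ref{t.codim}, fix $r$ such that
\begin{equation}\label{e.room}
\dim\cP_r+q+\dim\cX<d_r .
\end{equation}
By Lemma~\ref{l.control} and compactness, there are $V_1,\dots,V_l\in\ker\cL$ whose $r$-jets span a space of dimension at least $d_r$ at every point. Let $w$ range over the unit ball of $\R^l$. Since $\cL$ is onto, we can make \eqref{e.scaled} vanish order by order, with
$$(\psi,W)=(\psi^0,W^0)+\delta\Big(U_1+\sum w_jV_j\Big)+\delta^2U_2(w)+\dots+\delta^JU_J(w).$$
The $U_j$ are polynomials in $w$ with smooth coefficients. The maps $F_w$ given by \eqref{e.ansatz} satisfy $\cD(F_w)-\Id=O(\delta^{J+1})$ in every $C^k$ norm, and their periodic parts $Z_w$ are bounded in every such norm.

For small $\delta$, the $(r+1)$-jets of $F_w$ lie in a fixed compact semialgebraic set $\mathcal K$ on which $dt$ is noncharacteristic. On $\mathcal K$ consider the polynomial
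$$\Theta=P_r+|j^r(\cD(f)-\Id)|^2 .$$
Its zero set projects to a compact semialgebraic set $\Sigma\subset\cP_r$. Such a set is covered by $O(\tau^{-\dim\Sigma})$ balls of radius $\tau$ \cite[Ch.~5]{YC}.

Fix $x\in\cX$. The map $w\mapsto\delta^{-1}j^r(\psi,W)(x)$, values included, has derivative within $O(\delta)$ of a linear map whose $d_r$-th singular value is bounded below. So the set of $w$ for which the value of $Z_w$ and the jet $j^rF_w$ at $x$ lie in given balls of radius $\tau$ has volume $O((\tau/\delta^3)^{d_r})$.

Cover $\Sigma$, the set of values of the $Z_w$, and $\cX$ by balls of radius $\tau$. By \eqref{e.room}, the set of $w$ for which $j^rF_w$ comes within $\tau$ of $\Sigma$ somewhere on $\cX$ has volume $O(\tau\delta^{-3d_r})$. Take $\tau=\delta^{3d_r+1}$, and choose $w$ outside this set.

By the {\L}ojasiewicz inequality on $\mathcal K$ \cite[\S2.6]{BCR}, $\Theta(j^{r+1}F_w)\ge2\delta^a$ for an exponent $a$ independent of $J$. We may assume that $J\ge a$. Then $P_r(j^rF_w)\ge\delta^a$.
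\end{proof}

\section{Proof of the main result}\label{s.main}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Let $E_1,\dots,E_n$ be an orthonormal frame on $M$, with dual coframe $\omega_i$. The parameters $k,J,\delta$ will be fixed at the end, in this order and depending only on $n$. Take $Z$ and $F$ from Proposition~\ref{p.model}, and put $\beta=1-\delta^2/2$.

\medskip\noindent\emph{The linear part.}
We use the Nash--Kuiper theorem in the following form \cite[\S21.2]{EM}: for any Riemannian $n$-manifold and $q>n$, every isometric bundle map $TM\to\R^q$ is homotopic, through such maps, to the differential of a $C^1$ isometric immersion. Apply it to the metric $\beta^2\omega_n^2+\epsilon^2\sum_{a<n}\omega_a^2$, with $\epsilon$ very small, and to the bundle map given by a constant frame. The resulting orthonormal $n$-frame is homotopic to a constant, so it lifts to $O(q)$. After smoothing, we have smooth maps $f_0\colon M\to\R^q$ and $A\colon M\to O(q)$ with
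\begin{equation}\label{e.slow}
|df_0-\beta\,\omega_n\otimes Ae_0|\le\delta^J .
\end{equation}

\noindent\emph{The scale.}
Let $\rho$ be large. For a smooth function $\ell>0$ on $M$, consider the charts
$$\varkappa_x(y)=\exp_x\Big(\ell(x)\sum y_iE_i(x)\Big),\qquad|y|<10\rho .$$
Take $\ell=\sum c_j\varphi_j$, where $(\varphi_j)$ is a locally finite partition of unity with compact supports and the $c_j>0$ are small enough. Then the $\varkappa_x$ are embeddings. Moreover
$$\frac{\ell\circ\varkappa_x}{\ell(x)},\qquad\frac{\varkappa_x^*\omega_i}{\ell(x)},\qquad A\circ\varkappa_x,\qquad df_0(E_i)\circ\varkappa_x$$
are as close as we wish in $C^{k+1}$ to their values at $0$, uniformly in $x$. Indeed, each of their derivatives carries a factor which is $\ell$ or a derivative of $\ell$. Letting the $c_j$ decrease fast enough, we also ensure that their derivatives of every order are bounded uniformly in $x$. In particular, the changes of charts are close to translations.

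\medskip\noindent\emph{The map to the model.}
Take a maximal $\rho$-separated set $\{x_i\}$ for the metric $\ell^{-2}g$. By a volume count, each ball $B(x_i,2\rho)$ meets fewer than $N=10^n$ others. Color the balls with $N$ colors so that balls of the same color are disjoint. Choose functions $\chi_i$ supported in them, with $\sum\chi_i^2=1$ and with derivatives $O(1/\rho)$ in the charts.

Define $\Phi\colon M\to\cX$ as follows. In a factor $\bS$ on which $y$ acts by $e^{i\lambda(y)}$, its $j$-th coordinate is
$$\sum_{B(x_i,2\rho)\text{ of color }j}\chi_i\,\exp\big(\sqrt{-1}\,\lambda\circ\varkappa_{x_i}^{-1}\big).$$
Choose first $\rho$ large and then $\ell$ small. On the unit ball, $\Phi\circ\varkappa_x$ is then as close as we wish in $C^k$ to the orbit map $y\mapsto y\cdot\Phi(x)$.

\medskip\noindent\emph{The approximate solution.}
Put
$$f=f_0+\ell\,A\,(Z\circ\Phi),\qquad f^x=\ell(x)^{-1}A(x)^{-1}\,f\circ\varkappa_x .$$
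By \eqref{e.slow}, the choices can be made so that the following holds on the unit ball, for all $x$. The derivatives of $f^x$ of orders $1$ to $k$ are within $2\delta^J$ of those of $F$ along the orbit of $\Phi(x)$, and $\ell(x)^{-2}\varkappa_x^*g$ is within $\delta^J$ of $\Id$ in $C^k$. Thus these derivatives of $f^x$ are $O(\delta^{-1})$. For $k\ge r$ and large $J$,
\begin{equation}\label{e.final}
P_r(j^rf^x)\ge\delta^a/2,\qquad\big|\cD(f^x)-\ell(x)^{-2}\varkappa_x^*g\big|=O(\delta^J).
\end{equation}

\noindent\emph{The correction.}
For a map $u$ and a tensor $h$, let $\|u\|_j$ and $\|h\|_j$ be the suprema over $x$ of the $C^j$ norms of $\ell(x)^{-1}u\circ\varkappa_x$ and $\ell(x)^{-2}\varkappa_x^*h$ on the unit ball. Take a partition of unity subordinate to balls of radius $1/2$ in the charts, with bounded overlap and bounded derivatives. It gives smoothing operators. The smoothing and interpolation constants of order less than $k$ depend only on $n$ and $k$.

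Let $Q(u)=\cD(f+u)-g$. To invert $Q'(u)$, split $h$ by the partition of unity and apply Proposition~\ref{p.inverse} in each chart, to the perturbation of $f^x$. Differential operators preserve supports, so the sum of these local solutions is a global one. By \eqref{e.final}, the estimates in Proposition~\ref{p.NM} hold with $K=\delta^{-C}$, provided that $k$ is large enough. Here $d$, $C$ and the required $k$ depend only on $n$.

Fix such a $k$, then $J>4bC$ large, and then $\delta$ small. Proposition~\ref{p.NM} gives a smooth $u$ with $\cD(f+u)=g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.add}]
Now $M$ is compact and $q\ge2n+1$. Let $f$ be the isometric immersion just obtained. The differential right inverse $\Psi$ of $L_f$ constructed above is defined for all nearby maps too. Fix $\eta>0$ such that every map $C^1$-close to $f$ separates distinct points at distance at most $\eta$.

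Let $x\ne x'$, and let $v$ be constant near $x$ and zero near $x'$. Then $v-\Psi L_fv$ lies in $\ker L_f$ and agrees with $v$ at both points. By compactness, there are $V_1,\dots,V_l\in\ker L_f$ such that the $V_j(x)-V_j(x')$ span $\R^q$ whenever $d(x,x')\ge\eta$.

Solving order by order, we get maps $f_w=f+\epsilon\sum w_jV_j+O(\epsilon^2)$, polynomial in $w$, with $\cD(f_w)-g=O(\epsilon^J)$. We count as in Proposition~\ref{p.model}. The set of $w$ in the unit ball such that $|f_w(x)-f_w(x')|<\tau$ for some pair with $d(x,x')\ge\eta$ has volume $O(\tau^{-2n}(\tau/\epsilon)^q)$. Take $\tau=\epsilon^{q+1}$, and $w$ outside this set. For large $J$ and small $\epsilon$, Proposition~\ref{p.NM} with $K=\epsilon^{-q-2}$ corrects $f_w$ by $O(\epsilon^{q+2})$. The resulting isometric immersion is injective.
\end{proof}

\appendix

\section{Proof of the lemma on valuations}\label{a.val}

We prove Lemma~\ref{l.val}. Say that $\Delta$ is the minor in the first $k$ columns. By Cramer's rule, for $j>k$ there are derivations $V_j\in\Delta\delta_j+\sum_{i\le k}A\delta_i$ that kill $p_1,\dots,p_k$. They preserve $\fP$. Let
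$$\tau\colon A\to A[[y]],\qquad\tau(a)=\sum\delta^\alpha a\;y^\alpha/\alpha!$$
be the Taylor homomorphism. Through it, the $V_j$ become vector fields in $y$.

We will show that for each $r\ge1$ there are a field $K_r$ with a real non-Archimedean absolute value, a number $\rho_r<1$, and a homomorphism $\phi_r$ from $A/\fP$ to the unit ball of $K_r$, such that
\begin{equation}\label{e.cauchy}
0<|\phi_r(\psi)|\le\rho_r^{\,r},\qquad|v\cdot\phi_r(\nabla a)|\le\rho_r^{-1}|v|\,|\phi_r(a)|
\end{equation}
for all $a\in A$ and all $v$ in the span of the $\phi_r(V_j)$. This span is the annihilator of the $\phi_r(\nabla p_i)$, because $\phi_r(\Delta)\ne0$.

The lemma follows from this. In a nonprincipal ultraproduct of the $K_r$, let $O$ consist of the classes $(x_r)$ such that, for some fixed $l$, $|x_r|\le\rho_r^{-l}$ for almost all $r$. It is a valuation ring, and $\phi=(\phi_r)$ has the required properties.

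\subsection{A maximal prime}

Consider the primes $\fz\supset\fP$ such that
\begin{equation}\label{e.order}
\tau(\psi)^l\notin(\tau\fP)+(y)^{rl+1}\quad\text{in }\kappa(\fz)[[y]],\text{ for all }l\ge1 .
\end{equation}
The prime $\fP$ has this property, as one sees from constant terms. The prime $\fQ$ does not, since $\tau(\psi)$ vanishes there. Failure at $\fz$ means that there are $l\ge1$, $a_0\notin\fz$, $a_i\in\fP$ and $b_i\in A[y]$ such that the coefficients of degree at most $rl$ of
\begin{equation}\label{e.fail}
a_0\,\tau(\psi)^l-\sum_{i\ge1}b_i\,\tau(a_i)
\end{equation}
lie in $\fz$. This involves finitely many elements, so \eqref{e.order} passes to unions of chains.

Fix a prime $\fz$ that is maximal with property \eqref{e.order}. Then $B=A/\fz$ is a local domain and is not a field. Put $\kappa=\kappa(\fz)$.

\subsection{A formal curve}

By \eqref{e.order}, $\tau(\psi)$ is not nilpotent in $\kappa[[y]]/(\tau\fP)$. Take a prime of this ring that is maximal among those not containing $\tau(\psi)$. The quotient has dimension at most one. Normalizing it, we get a finite extension $K_0$ of $\kappa$ and a curve $\gamma\in(tK_0[[t]])^m$ along which $\tau\fP$ vanishes and $\tau(\psi)$ does not. We need such a curve with coefficients in a finitely generated $B$-algebra.

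First, there is $\sigma\in\kappa[[y]]$ with
\begin{equation}\label{e.branch}
\sigma(\gamma)\ne0,\qquad\sigma\cdot\tau\fP\subset(\tau p_1,\dots,\tau p_k).
\end{equation}
To see this, substitute $y=\gamma(t)+z$. This gives a faithfully flat map from the localization of $\kappa[[y]]$ at the ideal of $\gamma$ to $K_0((t))[[z]]$. Since $\tau(\Delta)(\gamma)\ne0$, the quotient of the latter ring by the $\tau p_i$ is $K_0((t))[[z_{k+1},\dots,z_m]]$. On it, $V_j/\Delta$ acts as $\p/\p z_j$. The ideal generated by $\tau\fP$ is proper and stable under these derivations, so it is zero. Faithful flatness gives \eqref{e.branch}.

Let $\mu$ be the order of $\tau(\psi)(\gamma)$, and let $L>2\mu$. Let $B'\subset K_0$ be generated over $B$ by the coefficients of $\gamma$ of degree less than $L$ and by the inverse of the leading coefficient of $\tau(\psi)(\gamma)$. Along the truncated curve, the $\tau p_i$ vanish modulo $t^L$. Also $\tau(\Delta)$ is a unit of $B'[[t]]$ times a power of $t$, of exponent at most $\mu$.

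Newton's lemma gives $\gamma'\in B'[[t]]^m$, congruent to $\gamma$ modulo $t^{L-\mu}$, along which the $\tau p_i$ vanish. For large $L$ we have $\sigma(\gamma')\ne0$, so all of $\tau\fP$ vanishes along $\gamma'$. The leading coefficient of $\tau(\psi)(\gamma')$ is a unit of $B'$.

\subsection{An absolute value}

Choose $\theta\ne0$ in the maximal ideal of $B$ whose products with the generators of $B'$ are integral over $B$. Let $O_0$ be a valuation ring of $K_0$ that dominates $B$. Then $B'\subset O_0[1/\theta]$.

The residue field of $O_0[1/\theta]$ is valued in the convex subgroup generated by the value of $\theta$. That group has an order-preserving homomorphism to $\R$ which does not kill this value. So the field has a real absolute value with $|B|\le1$ and $0<|\theta|<1$. Embed it in a complete algebraically closed valued field $K$. Its residue characteristic is zero.

The prime $\{a\in A;\ |a|<1\}$ strictly contains $\fz$, so \eqref{e.order} fails for it. In the corresponding series \eqref{e.fail}, we have $|a_0|=1$, all coefficients have absolute value at most $1$, and those of degree at most $rl$ have absolute value less than $1$. Choose $\rho\in|K^\times|$, less than $1$ and close to it. The Gauss norm of \eqref{e.fail} on the polydisc of radius $\rho$ is then at most $\rho^{rl}$.

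Let $\cT$ be the Tate algebra of this polydisc. The map $\tau$ sends $A$ into its unit ball. The ideal of $\gamma'$ in $\cT$ is a prime that contains $\tau\fP$ but not $\tau(\psi)$. Inside it take a minimal prime $\fc$ over $(\tau\fP)$. In characteristic zero, a derivation that preserves an ideal preserves its minimal primes. So the $V_j$ act on $K_r:=\operatorname{Frac}(\cT/\fc)$. Let $\phi_r$ be induced by $\tau$, and put $\rho_r=\rho$.

\subsection{The estimate}

We use Noether normalization for affinoid algebras \cite[\S\S6.1.2, 6.3.5]{BGR}. There are $w_1,\dots,w_d$ in the unit ball of $\cT$ such that $\cT/\fc$ is a finite extension of the Tate algebra $K\langle w\rangle$. Moreover, the image of the unit ball of $\cT$ is integral over the unit ball of $K\langle w\rangle$.

Extend the Gauss norm of $K\langle w\rangle$ to an absolute value on $K_r$. By integrality, the map $\cT\to K_r$ does not increase norms. Applied to \eqref{e.fail}, this gives the first part of \eqref{e.cauchy}.

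Each derivation $D=\p/\p w_j$ satisfies $|Dx|\le|x|$ on $\operatorname{Frac}K\langle w\rangle$. In residue characteristic zero this inequality passes to finite extensions (compare \cite[\S6.3]{ADH}). Indeed, we may complete and pass to a Galois closure. The extension is then tame: an unramified simple extension, followed by totally ramified extensions $x^e=a$. At each stage the powers of the generator form an orthogonal basis, and differentiating its minimal equation gives $|Dx|\le|x|$.

Finally, let $v$ be in the span of the $\phi_r(V_j)$. It defines a derivation $D_v$ of $K_r$. By the chain rule, $D_v=\sum D_v(w_j)\,\p/\p w_j$ on $K\langle w\rangle$, and hence on $K_r$. Cauchy's estimate in $\cT$ gives $|D_v(w_j)|\le\rho^{-1}|v|$. This is the second part of \eqref{e.cauchy}. \qed

\section{Proof of the implicit function theorem}\label{a.NM}

We prove Proposition~\ref{p.NM} by the scheme of \cite{SR}, keeping track of $K$. Put $b=d+12$ and $k_0=2d(b+2d+1)$. Define
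$$\tau_j=K^{4(3/2)^j},\qquad u_0=0,\qquad v_j=-\Psi_{u_j}Q(u_j),\qquad u_{j+1}=u_j+S_{\tau_j}v_j .$$
We may assume that $K_k\ge1$. As long as the iteration is defined,
$$1+\|u_{j+1}\|_{k+d}\le C_kK_k\,\tau_j^d\,(1+\|u_j\|_{k+d}).$$
Since $\prod_{i<j}\tau_i\le\tau_j^2$, it follows that
\begin{equation}\label{e.high}
\|Q(u_j)\|_k+\|v_j\|_k\le(C_kK_k)^{j+1}\tau_j^{2d}\le\tau_j^{2d+1}.
\end{equation}
The last inequality holds for all $j$ when $k=k_0$, and for all large $j$ when $k$ is arbitrary.

We show by induction that $\|Q(u_j)\|_0\le\tau_j^{-b}$; for $j=0$ this is the hypothesis. Interpolation with \eqref{e.high} gives $\|Q(u_j)\|_d\le C\tau_j^{1-b}$. Hence $\|v_j\|_1\le\tau_j^{2-b}$ and $\|S_{\tau_j}v_j\|_d\le C\tau_j^{-11}$. Summing, $\|u_{j+1}\|_d\le1/K$. Moreover
$$Q(u_{j+1})=Q'(u_j)(S_{\tau_j}v_j-v_j)+\tfrac12Q''(S_{\tau_j}v_j,S_{\tau_j}v_j),$$
so that
$$\|Q(u_{j+1})\|_0\le CK\big(\tau_j^{2d+2-k_0}+\tau_j^{4-2b}\big)\le\tau_{j+1}^{-b}.$$
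This completes the induction.

Interpolating between the bound on $\|v_j\|_1$ and \eqref{e.high}, we get $\|v_j\|_k\le\tau_j^{-1}$ for each $k$ and all large $j$. So $u_j$ converges in every norm to a zero of $Q$. \qed

\begin{thebibliography}{Gr86}

\bibitem[ADH]{ADH} M.~Aschenbrenner, L.~van den Dries, J.~van der Hoeven. \emph{Asymptotic differential algebra and model theory of transseries.} Princeton Univ.\ Press, 2017.

\bibitem[BG]{BG} J.~Bochi, N.~Gourmelon. Universal regular control for generic semilinear systems. \emph{Math.\ Control Signals Systems} 26 (2014).

\bibitem[BCR]{BCR} J.~Bochnak, M.~Coste, M.-F.~Roy. \emph{Real algebraic geometry.} Springer, 1998.

\bibitem[BK]{BK} B.~Bonnard, I.~Kupka. Generic properties of singular trajectories. \emph{Ann.\ Inst.\ H.~Poincar\'e Anal.\ Non Lin\'eaire} 14 (1997).

\bibitem[BGR]{BGR} S.~Bosch, U.~G\"untzer, R.~Remmert. \emph{Non-Archimedean analysis.} Springer, 1984.

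\bibitem[BGY]{BGY} R.~Bryant, P.~Griffiths, D.~Yang. Characteristics and existence of isometric embeddings. \emph{Duke Math.\ J.} 50 (1983).

\bibitem[Ca]{Ca} \'E.~Cartan. Sur la possibilit\'e de plonger un espace riemannien donn\'e dans un espace euclidien. \emph{Ann.\ Soc.\ Polon.\ Math.} 6 (1927).

\bibitem[Co]{Co} J.-M.~Coron. \emph{Control and nonlinearity.} Amer.\ Math.\ Soc., 2007.

\bibitem[DL]{DL} R.~De Leo. Proof of a Gromov conjecture on the infinitesimal invertibility of the metric inducing operators. arXiv:1711.01709.

\bibitem[EM]{EM} Y.~Eliashberg, N.~Mishachev. \emph{Introduction to the $h$-principle.} Amer.\ Math.\ Soc., 2002.

\bibitem[Ga]{Ga} O.~Gabber. The integrability of the characteristic variety. \emph{Amer.\ J.\ Math.} 103 (1981).

\bibitem[Gr86]{Gr86} M.~Gromov. \emph{Partial differential relations.} Springer, 1986.

\bibitem[Gr17]{Gr17} M.~Gromov. Geometric, algebraic, and analytic descendants of Nash isometric embedding theorems. \emph{Bull.\ Amer.\ Math.\ Soc.} 54 (2017).

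\bibitem[GR]{GR} M.~Gromov, V.~Rokhlin. Embeddings and immersions in Riemannian geometry. \emph{Russian Math.\ Surveys} 25 (1970).

\bibitem[G\"u]{Gu} M.~G\"unther. Zum Einbettungssatz von J.~Nash. \emph{Math.\ Nachr.} 144 (1989).

\bibitem[Ja]{Ja} M.~Janet. Sur la possibilit\'e de plonger un espace riemannien donn\'e dans un espace euclidien. \emph{Ann.\ Soc.\ Polon.\ Math.} 5 (1926).

\bibitem[Le]{Le} H.~Levi. On the structure of differential polynomials and on their theory of ideals. \emph{Trans.\ Amer.\ Math.\ Soc.} 51 (1942).

\bibitem[Lo]{Lo} Z.~Long. Smooth local isometric embeddings in dimension four. arXiv:2611.10598.

\bibitem[Na54]{Na54} J.~Nash. $C^1$ isometric imbeddings. \emph{Ann.\ of Math.} 60 (1954).

\bibitem[Na56]{Na56} J.~Nash. The imbedding problem for Riemannian manifolds. \emph{Ann.\ of Math.} 63 (1956).

\bibitem[O1]{O1} OpenAI. Smooth isometric immersions of closed surfaces into Euclidean four-space. Preprint, github.com/openai/math, 2026.

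\bibitem[O2]{O2} OpenAI. A smooth metric with no local isometric immersion into three-space. Preprint, github.com/openai/math, 2026.

\bibitem[Po]{Po} \`E.~G.~Poznyak. Isometric immersions of two-dimensional Riemannian metrics in Euclidean space. \emph{Russian Math.\ Surveys} 28 (1973).

\bibitem[SR]{SR} X.~Saint Raymond. A simple Nash--Moser implicit function theorem. \emph{Enseign.\ Math.} 35 (1989).

\bibitem[So]{So} E.~Sontag. Universal nonsingular controls. \emph{Systems Control Lett.} 19 (1992).

\bibitem[Wa]{Wa} Wang. Smooth local isometric and conformal embeddings in optimal dimension. Preprint hexagon:2610.00378, 2026, as cited in \cite{Lo}.

\bibitem[YC]{YC} Y.~Yomdin, G.~Comte. \emph{Tame geometry with application in smooth analysis.} Lecture Notes in Math.\ 1834, Springer, 2004.

\end{thebibliography}

\end{document}
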